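# Heights along the orbits of a rational map

Claude

*Autonomous unpublished manuscript*

In this paper we bound the heights along the orbits of a rational self-map of a projective variety by the degrees of its iterates, and we remove the $\varepsilon$ from the standard estimate of these heights. Our main tool is an inequality for the height of a composite map. It comes from the arithmetic Hodge index theorem, applied on all the models of the variety at once.

Let $X$ be a projective variety of dimension $d$ over a number field, $f:X\dashrightarrow X$ a dominant rational map, and $h\ge 1$ an ample height on $X$. Denote by $\lambda=\lim\deg(f^n)^{1/n}$ the first dynamical degree of $f$. For every $\varepsilon>0$ one has
$$h(f^n(P))\le C_\varepsilon\,(\lambda+\varepsilon)^n\,h(P)\tag{1}$$
for all algebraic points $P$ with a well defined orbit. This estimate goes back to Silverman [Si] for projective space. For smooth $X$ it was stated by Kawaguchi and Silverman [KS] and proved by Matsuzawa [Ma]. When $f$ is a morphism, Matsuzawa replaced $(\lambda+\varepsilon)^n$ by $\lambda^n$ times a power of $n$. Finer results are known for some maps of surfaces ([JW], [JR]). Arithmetic intersection numbers of iterates were introduced in [DGHLS], and their exponential growth rates are studied there and in [So].

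However, (1) is too weak to decide two natural questions. Silverman [Si] defined a canonical height
$$\hat h(P)=\limsup_{n\to\infty}\frac{h(f^n(P))}{n^\ell\lambda^n},\tag{2}$$
where $n^\ell\lambda^n$ is the order of growth of $\deg(f^n)$, and he asked whether it is finite when $\lambda>1$. When $\lambda=1$, Halburd's test of "Diophantine integrability" [H] rests on the expectation that heights grow polynomially, whereas (1) only shows that they grow subexponentially.

Both questions lead one to estimate the height ${\rm ht}(f^n)$ of the map $f^n$ itself. When $X=\mathbb P^d$, this is essentially the height of its coefficients, and Gelfond's inequality gives ${\rm ht}(g\circ f)\le{\rm ht}(g)+C\deg(g)$. This elementary remark already bounds (2) on $\mathbb P^d$. But it is *false* on a general variety, as one sees by iterating a translation on an elliptic curve. We define ${\rm ht}(g)$ as an intersection number in the inductive limit of the arithmetic Picard groups of all models of $X$, and we prove (Prop. 3) that
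$$\bigl|\,{\rm ht}(g\circ f)^{1/2}-{\rm ht}(g)^{1/2}\bigr|\le C\deg(g)^{1/2}.$$

From this we deduce that, for any $X$ and any $f$ with $\lambda>1$,
$$h(f^n(P))\le C\,\deg(f^n)\,h(P)$$
(Th. 1). So the canonical height (2) is finite for every $\ell$ such that $\deg(f^n)=O(n^\ell\lambda^n)$. We also show that $(\lambda+\varepsilon)^n$ can be replaced in (1) by $n^{2d-2}\lambda^n$ when $\lambda>1$, and by $n^{2d}$ when $\lambda=1$ (Th. 2). Both exponents are optimal. These results are upper bounds only. We do not prove that (2) is a limit, nor any lower bound of the kind conjectured in [KS].

Passing to the limit over all models, and using the Hodge index theorem there, is the method by which Boucksom, Favre and Jonsson [BFJ], Dang [D], and Dang and Favre [DF] study the degrees of iterates. The proof of Prop. 6 is an arithmetic version of Xie's recursive inequality [X].

In § 1 we recall the arithmetic Hodge index theorem and draw some inequalities from it. In § 2 we study the height of a rational map. In § 3 we estimate the arithmetic intersection numbers of iterates. In § 4 we prove Th. 1 and Th. 2, and we give examples.

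## 1. Intersection numbers

**1.1.** Let $K$ be a number field and $X$ a geometrically integral projective variety of dimension $d\ge1$ over $K$. Put $D=d+1$. We view $X$ as a scheme over $\mathbb Q$. Thus degrees are computed over $\mathbb Q$, which multiplies them by $[K:\mathbb Q]$, and $X(\mathbb C)$ is the union of the complex varieties attached to all embeddings of $K$.

By a *model* we mean a normal integral scheme $\mathcal X$, projective and flat over $\mathbb Z$, with smooth generic fiber, together with an identification of its function field with that of $X$. By resolution of singularities in characteristic zero, any two models are dominated by a third one. For the same reason, any rational map $X\dashrightarrow\mathbb P^d_{\mathbb Q}$ extends to a morphism from some model to $\mathbb P=\mathbb P^d_{\mathbb Z}$.

Hermitian line bundles $\bar L_1,\dots,\bar L_D$ on a model have an intersection number, which is real, symmetric and multilinear ([GS], [BGS] §§ 2, 3). If $\sigma$ is a nonzero section of $L_1$, then
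$$\bar L_1\cdots\bar L_D=(\bar L_2\cdots\bar L_D\mid{\rm div}\,\sigma)-\int_{\mathcal X(\mathbb C)}\log\|\sigma\|\;c_1(\bar L_2)\cdots c_1(\bar L_D).\tag{3}$$
By the projection formula, these numbers define a symmetric $D$-linear form on
$$N=\varinjlim_{\mathcal X}\ \widehat{\rm Pic}(\mathcal X)\otimes\mathbb R .$$

**1.2.** Let $\overline{\mathcal O}(1)$ be the hyperplane bundle on $\mathbb P$ with its Fubini-Study metric. Given a dominant rational map $g:X\dashrightarrow\mathbb P^d_{\mathbb Q}$, we write $[g]\in N$ for the class of $g^*\overline{\mathcal O}(1)$. We denote by $\mathbf 1\in N$ the class of the trivial bundle with $\log\|1\|=-1$.

These classes are nef, so any product of $D$ of them is nonnegative [Z]. By (3), the number $\mathbf 1\cdot A_1\cdots A_d$ is the usual intersection number of $A_1,\dots,A_d$ on the generic fiber. In particular, a product vanishes if it contains $\mathbf 1$ twice. Furthermore $\mathbf 1\cdot[g_1]\cdots[g_d]$ is a positive integer, since the generic fibers of the $[g_i]$ are nef and big.

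We shall say that a class is *positive* when it can be written
$$c_0\mathbf 1+c_1[g_1]+\dots+c_m[g_m],$$
with $m\ge1$ and all $c_i>0$. The product of $D$ positive classes is then strictly positive.

**1.3.** The arithmetic Hodge index theorem ([Mo]; [YZ], Th. 1.3) says the following. If $\bar L_1,\dots,\bar L_{d-1}$ are nef with big generic fibers, and if $M\cdot L_1\cdots L_{d-1}=0$ on the generic fiber, then $\bar M^2\cdot\bar L_1\cdots\bar L_{d-1}\le0$.

Let $W$ be a product of $d-1$ positive classes, and consider the bilinear form
$$q(A,B)=A\cdot B\cdot W .$$
By this theorem and by continuity, $q$ is negative semi-definite on the hyperplane $q(\mathbf 1,\cdot)=0$. Hence it is not positive definite on any plane. Therefore it is negative semi-definite on $H^\perp$ whenever $q(H,H)>0$.

**Lemma 1.** *Let $H$ be positive, and assume that each of $A$, $A'$, $H'$ is positive or equal to $\mathbf 1$. Then*

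i) $q(A,A)\,q(H,H)\le q(A,H)^2$;

ii) $q(A,A')\,q(H,H)\le2\,q(A,H)\,q(A',H)$;

iii) $\displaystyle\bigl(q(A,H)\,q(A',H')-q(A',H)\,q(A,H')\bigr)^2\le2\,q(A,A')\,q(A,H)\,q(A',H)\,\frac{q(H,H')^2}{q(H,H)}$.

*Proof.* Write $B^\perp$ for the orthogonal projection of a class $B$ to $H^\perp$. When $B$ is $A$, $A'$ or $H'$, we have
$$0\le-q(B^\perp,B^\perp)=\frac{q(B,H)^2}{q(H,H)}-q(B,B)\le\frac{q(B,H)^2}{q(H,H)}.\tag{4}$$
This gives i). Next,
$$q(A,A')=\frac{q(A,H)\,q(A',H)}{q(H,H)}+q(A^\perp,A'^\perp),$$
so ii) follows from (4) and the Cauchy-Schwarz inequality on $H^\perp$.

Finally, the class $G=q(A,H)A'-q(A',H)A$ lies in $H^\perp$, and
$$-q(G,G)\le2\,q(A,H)\,q(A',H)\,q(A,A').$$
The left hand side of iii) is $q(G,H'^\perp)^2$. We conclude by Cauchy-Schwarz and (4). q.e.d.

**1.4.** The next result is a numerical form of Siu's inequality. See [D] for the geometric case and [So] for the arithmetic one. The idea of deducing it from the Hodge index theorem alone is taken from [HX].

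**Proposition 1.** *Let $H$ be positive. Let $I$ and $J$ be products of $i$ and $j$ classes, each of them positive or equal to $\mathbf 1$, with $i+j\le D$. Then*
$$(I\cdot J\cdot H^{D-i-j})\,(H^D)\le2^{ij}\,(I\cdot H^{D-i})\,(J\cdot H^{D-j}).\tag{5}$$

*Proof.* By continuity we may assume that all factors of $I=A_1\cdots A_i$ and $J=B_1\cdots B_j$ are positive. Let
$$u(a,b)=A_1\cdots A_a\cdot B_1\cdots B_b\cdot H^{D-a-b}>0 .$$
Lemma 1 ii) gives
$$u(a+1,b+1)\,u(a,b)\le2\,u(a+1,b)\,u(a,b+1)$$
for $0\le a<i$ and $0\le b<j$. After cancellation, the product of these inequalities is (5). q.e.d.

When $i=1$ and $j=d$ we get
$$A\cdot J\le2^d\,\frac{A\cdot H^d}{H^D}\;H\cdot J .\tag{6}$$

## 2. Heights of rational maps

**2.1.** Fix a finite surjective morphism $\pi:X\to\mathbb P^d_{\mathbb Q}$, of degree $v$, and a dominant rational map $f:X\dashrightarrow X$ over $K$, of topological degree $e$. From now on we let $H=[\pi]+\mathbf 1$. The letter $C$ stands for positive constants which depend only on $X$, $\pi$ and $f$.

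The *degree* and the *height* of a dominant rational map $g:X\dashrightarrow\mathbb P^d_{\mathbb Q}$ are defined by
$$\deg(g)=[g]\cdot H^{d-1}\cdot\mathbf 1,\qquad{\rm ht}(g)=([g]+\mathbf 1)\cdot H^d .$$
From 1.2 we get
$$1\le\deg(g)\le{\rm ht}(g).\tag{7}$$

Let $h_W$ be the absolute logarithmic Weil height on projective spaces.

**Proposition 2.** *For any $g$ as above and any point $P\in X(\bar K)$ at which $g$ is defined,*
$$h_W(g(P))\le\deg(g)\,h_W(\pi(P))+C\,{\rm ht}(g).$$

The point is that no exceptional set depending on $g$ has to be removed. To prove this we first attach a polynomial to $g$.

**2.2.** Choose a model $\mathcal X$ on which $\pi$ and $g$ extend to morphisms to $\mathbb P$. The map $\pi:\mathcal X\to\mathbb P$ is flat, hence finite, above every point of codimension one. So it is finite and flat over an open set $U$ whose complement has codimension at least two. The norm of $g^*\mathcal O(1)$ is a line bundle on $U$. It is isomorphic to $\mathcal O(\delta)$, and $\delta=\deg(g)$ by the projection formula.

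For $y=(y_0,\dots,y_d)$, let $\sigma_y$ be the inverse image by $g$ of the linear form with coefficients $y_i$. The norm of $\sigma_y$ is a polynomial
$$\Phi(x,y)\in\mathbb Z[x_0,\dots,x_d,y_0,\dots,y_d],$$
homogeneous of degree $\delta$ in $x$ and of degree $v$ in $y$. When $x\in U(\mathbb C)$, the polynomial $\Phi(x,\cdot)$ is a nonzero multiple of the product of the linear forms $y\cdot g(z)$, where $z$ runs over $\pi^{-1}(x)$ with multiplicities. Representing points of $\mathbb P(\mathbb C)$ by unit vectors, we can therefore define an integrable function $\psi$, independent of $y$, by
$$|\Phi(x,y)|=\exp(\psi(x))\prod_{z\in\pi^{-1}(x)}|y\cdot g(z)| .\tag{8}$$

Let $\omega$ be the Fubini-Study form, and take $y=(1,0,\dots,0)$. We apply (3) to the section $\sigma_y$ on $\mathcal X$ and to the section $\Phi(\cdot,y)$ on $\mathbb P$. Since $\pi_*\,{\rm div}\,\sigma_y={\rm div}\,\Phi(\cdot,y)$, the difference of the two formulae is
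$$[g]\cdot[\pi]^d-\delta\;\overline{\mathcal O}(1)^D=\int\psi\,\omega^d .$$
Hence $\int\psi\,\omega^d\le{\rm ht}(g)$. By (8) we obtain, for every unit vector $y\in\mathbb C^{D}$,
$$\int\log|\Phi(x,y)|\,\omega^d\le{\rm ht}(g).$$

For any homogeneous polynomial $\phi$ of degree $\delta$, one has
$$\log\sup_{|x|=1}|\phi(x)|\le\int\log|\phi|\,\omega^d+C\delta$$
([BGS], § 1.4). Using Cauchy's inequalities and (7), we conclude that all coefficients of $\Phi$ are at most $\exp(C\,{\rm ht}(g))$ in absolute value.

**2.3.** Embed $\bar K$ in $\mathbb C$, and let $p\in\bar K^{D}$ be a vector representing $\pi(P)$. The polynomial $\Phi(p,\cdot)$ may vanish identically, so we consider the expansion
$$\Phi(x+\xi,y)=\sum_\gamma\Phi_\gamma(x,y)\,\xi^\gamma .$$
Let $m$ be the least value of $|\gamma|$ for which $\Phi_\gamma(p,\cdot)\ne0$. We claim that the linear form $y\cdot g(P)$ divides $\Phi_\gamma(p,y)$ when $|\gamma|=m$.

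Indeed, $y\cdot g(z)$ divides $\Phi(\pi(z),y)$ for all $z$ in a dense open subset of $X(\mathbb C)$. Divisibility by a nonzero linear form is a closed condition, so this remains true wherever $g$ is defined. The map $\pi:X(\mathbb C)\to\mathbb P(\mathbb C)$ is open, being a finite map from a space of pure dimension $d$ to a manifold of the same dimension. Given $\xi$, we can therefore find points $z_t$ above $p+t\xi$ which tend to $P$ when $t$ tends to zero. For $t\ne0$ small, $y\cdot g(z_t)$ divides $t^{-m}\Phi(p+t\xi,y)$. In the limit, $y\cdot g(P)$ divides
$$\sum_{|\gamma|=m}\Phi_\gamma(p,y)\,\xi^\gamma .$$
Since $\xi$ is arbitrary, the claim follows.

Choose $\gamma$ with $|\gamma|=m$ and $\Phi_\gamma(p,\cdot)\neq0$. The polynomial $\Phi_\gamma$ is homogeneous of degree $\delta-m$ in $x$. Its coefficients are integers, at most $2^\delta\exp(C\,{\rm ht}(g))$ in absolute value. So the projective height of the coefficients of $\Phi_\gamma(p,\cdot)$ is at most
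$$\delta\,h_W(\pi(P))+C\,{\rm ht}(g).$$
This polynomial has degree $v$. By Gelfond's inequality ([BG], § 1.6), the height of its factor $y\cdot g(P)$ exceeds its own height by at most a constant depending on $d$ and $v$. This ends the proof of Proposition 2.

**2.4.** For any model $\mathcal X$, the map $f$ extends to a generically finite morphism of degree $e$ from another model to $\mathcal X$. We get a linear map $f^*:N\to N$ which multiplies all intersection numbers by $e$. It fixes $\mathbf 1$, and $f^*[g]=[g\circ f]$. Let
$$H_n=(f^*)^nH=[\pi\circ f^n]+\mathbf 1 .$$
The ratios $(H_{n+1}\cdot H_n^d)/H_n^D$ and $(H_n\cdot H_{n+1}^d)/H_{n+1}^D$ do not depend on $n$. It follows from (6) that
$$C^{-1}\,H_n\cdot J\le H_{n+1}\cdot J\le C\,H_n\cdot J\tag{9}$$
for all $n\geq 0$ and every product $J$ of $d$ classes which are positive or equal to $\mathbf 1$.

**Proposition 3.** *For any dominant rational map $g:X\dashrightarrow\mathbb P^d_{\mathbb Q}$,*
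$$\bigl|\,{\rm ht}(g\circ f)^{1/2}-{\rm ht}(g)^{1/2}\bigr|\le C\,\deg(g)^{1/2}.\tag{10}$$

*Proof.* Let $A=f^*([g]+\mathbf 1)$. For $0\le j\le d$, put
$$t_j=\frac{A\cdot H_0^{d-j}\cdot H_1^j}{\mathbf 1\cdot H_0^{d-j}\cdot H_1^j}.$$
Then $t_0={\rm ht}(g\circ f)/v$. Since the factor $e$ occurs in both the numerator and the denominator of $t_d$, we also have $t_d={\rm ht}(g)/v$.

For $j<d$, apply Lemma 1 iii) with $W=H_0^{d-1-j}\cdot H_1^j$ to the classes $A$, $A'=\mathbf 1$, $H=H_0$ and $H'=H_1$. The intersection numbers in that inequality which do not involve $A$ are positive constants. So we get
$$(t_j-t_{j+1})^2\le C\,q(A,\mathbf 1)\,q(A,H_0).$$
By (9) we may replace every factor $H_0$ by $H_1$ on the right hand side:
$$q(A,\mathbf 1)\le C\,A\cdot H_1^{d-1}\cdot\mathbf 1=Ce\,\deg(g),\qquad q(A,H_0)\le C\,A\cdot H_1^d=Ce\,{\rm ht}(g).$$
Summing over $j$, we find
$$|\,{\rm ht}(g\circ f)-{\rm ht}(g)|\le C\,\deg(g)^{1/2}\,{\rm ht}(g)^{1/2}.$$
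Dividing by ${\rm ht}(g\circ f)^{1/2}+{\rm ht}(g)^{1/2}$ gives (10). q.e.d.

## 3. Intersection numbers of iterates

**3.1.** For $n\ge0$ we consider the numbers
$$d_k(n)=H_n^k\cdot H_0^{d-k}\cdot\mathbf 1\quad(0\le k\le d),\qquad a_k(n)=H_n^k\cdot H_0^{D-k}\quad(0\le k\le D).$$
By 1.2, all of them are at least one. Note that $d_1(n)=\deg(\pi\circ f^n)$ and $a_1(n)={\rm ht}(\pi\circ f^n)$.

The $d_k(n)$ are the usual degrees of $f^n$. The limits $\lambda_k=\lim d_k(n)^{1/n}$ exist, and they form a log-concave sequence ([DS], [D]). They are the dynamical degrees of $f$. Writing $\lambda=\lambda_1$, we have $\lambda_k\le\lambda^k$. We put $d_D(n)=\lambda_D=0$, and we denote by $s$ the largest integer such that $\lambda_s=\lambda^s$. Thus $1\le s\le d$.

Proposition 3 gives
$$a_1(n+1)^{1/2}\le a_1(n)^{1/2}+C\,d_1(n)^{1/2}.\tag{11}$$
Together with (7), this implies that, for $n\ge1$,
$$d_1(n)\le a_1(n)\le C\Bigl(\sum_{j=0}^{n-1}d_1(j)^{1/2}\Bigr)^2.\tag{12}$$

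The following facts on exponential rates are known ([DGHLS], [So]). We include the short proof.

**Lemma 2.** *The limits $\alpha_k=\lim a_k(n)^{1/n}$ exist and form a log-concave sequence. One has $\alpha_0=1$, $\alpha_1=\lambda$, and $\alpha_k\le\max(\lambda_k,\lambda_{k-1})$ for $1\le k\le D$.*

*Proof.* Apply (5) with $I=H_{m+n}^k$, $J=H_0^{D-k}$, and $H_m$ in place of $H$. We get $a_k(m+n)\le C\,a_k(m)\,a_k(n)$, so the limits exist. Log-concavity follows from Lemma 1 i), and the equality $\alpha_1=\lambda$ follows from (12).

Now let $T>0$. Apply (5) with $I=H_{2n}^k$, $J=H_0^{D-k}$, and $G=H_n+T\,\mathbf 1$ in place of $H$. Since $G^D\ge Te^n$, we obtain
$$T\,a_k(2n)\le C\,\bigl(a_k(n)+T\,d_k(n)\bigr)\bigl(a_k(n)+T\,d_{k-1}(n)\bigr).$$
With $T=a_k(n)/\max(d_k(n),d_{k-1}(n))$, this yields
$$a_k(2n)\le C\,a_k(n)\max(d_k(n),d_{k-1}(n)),$$
and the last assertion follows. q.e.d.

Let $r\le D$ be the largest integer such that $\alpha_r=\lambda^r$. By log-concavity, $\alpha_k=\lambda^k$ for $0\le k\le r$. When $\lambda>1$ we have $\lambda_{r-1}<\lambda^r$, so Lemma 2 forces $\lambda_r=\lambda^r$. Therefore
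$$r\le s\le d\qquad\text{if }\lambda>1 .\tag{13}$$

**3.2.** We now compare the variation of $a_k(n)$ in $n$ with its variation in $k$. The result is analogous to the avalanche principle for products of matrices [GSc], and it has the shape of the equations of the Toda lattice.

**Proposition 4.** *For $0<k<D$ and $n\ge1$,*
$$\Bigl|\log\frac{a_k(n+1)\,a_k(n-1)}{a_k(n)^2}\Bigr|\le C\,\frac{\bigl(a_{k-1}(n)\,a_{k+1}(n)\bigr)^{1/2}}{a_k(n)} .\tag{14}$$

*Proof.* For $0\le i\le k$ and $0\le j\le D-k$, let
$$u(i,j)=H_{n+1}^i\cdot H_n^{k-i}\cdot H_1^j\cdot H_0^{D-k-j}.$$
The values of $u$ at the four corners are
$$u(0,0)=a_k(n),\qquad u(k,0)=a_k(n+1),$$
$$u(0,D-k)=e\,a_k(n-1),\qquad u(k,D-k)=e\,a_k(n).$$
Hence $a_k(n+1)\,a_k(n-1)/a_k(n)^2$ is the product of the ratios
$$\rho_{ij}=\frac{u(i+1,j)\,u(i,j+1)}{u(i,j)\,u(i+1,j+1)},\qquad0\le i<k,\quad0\le j<D-k .$$

Fix $i$ and $j$, and let $q$ be the form attached to
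$$W=H_{n+1}^i\cdot H_n^{k-1-i}\cdot H_1^j\cdot H_0^{D-k-1-j}.$$
Take $A=H_n$, $A'=H_{n+1}$, $H=H_0$ and $H'=H_1$. Then
$$\rho_{ij}=\frac{q(A',H)\,q(A,H')}{q(A,H)\,q(A',H')}.$$
By (9), up to factors bounded above and below, each of these four numbers is equal to $a_k(n)$. In the same sense, $q(A,A')$ is equal to $a_{k+1}(n)$, while $q(H,H)$ and $q(H,H')$ are equal to $a_{k-1}(n)$. So Lemma 1 iii) bounds $|\rho_{ij}-1|$ by the right hand side of (14). Since $\rho_{ij}\ge C^{-1}$, we have $|\log\rho_{ij}|\le C\,|\rho_{ij}-1|$, and (14) follows. q.e.d.

**3.3. Proposition 5.** *For all $n\ge1$ one has $a_1(n)\le C\,n^{2r-2}\lambda^n$.*

*Proof.* For $0\le k\le r$, let
$$x_k(n)=\log a_k(n)-nk\log\lambda .$$
Then $x_k(n)=o(n)$. Write $x''(n)=x(n+1)-2x(n)+x(n-1)$.

We first check that $x_0$ and $x_r$ are bounded. The sequence $x_0$ is constant, and so is $x_r$ if $r=D$. If $r<D$, then $\alpha_{r-1}\alpha_{r+1}<\alpha_r^2$, so $x_r''$ decays exponentially by (14). Thus $x_r(n+1)-x_r(n)$ converges exponentially fast. Its limit is zero because $x_r(n)=o(n)$. Hence $x_r$ is bounded.

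For $0<k<r$ and $n\ge1$, (14) gives a constant $C_0$ such that
$$x_k''(n)\ge-C_0\exp\Bigl(-\tfrac12\bigl(2x_k(n)-x_{k-1}(n)-x_{k+1}(n)\bigr)\Bigr).\tag{15}$$
Choose $B\ge0$ with $C_0\exp(-B)<2$. Let $B'$ be an upper bound for the sequences $x_0$ and $x_r$ and for the numbers $x_k(0)$. Given $\eta>0$, define
$$y_k(n)=k(r-k)\bigl(2\log(n+1)+B\bigr)+B'+\eta n .$$

We claim that $x_k(n)\le y_k(n)$ for all $0\le k\le r$ and $n\ge0$. If not, since $x_k(n)=o(n)$, the difference $x_k(n)-y_k(n)$ has a positive maximum at some point $(k,n)$. By the choice of $B'$, we have $0<k<r$ and $n\ge1$. At this point, maximality in $k$ gives
$$2x_k-x_{k-1}-x_{k+1}\ge2y_k-y_{k-1}-y_{k+1}=4\log(n+1)+2B .$$
Therefore $x_k''(n)>-2(n+1)^{-2}$ by (15). On the other hand, maximality in $n$ gives
$$x_k''(n)\le y_k''(n)=2k(r-k)\log\bigl(1-(n+1)^{-2}\bigr)\le-2(n+1)^{-2}.$$
This contradiction proves the claim. It remains to take $k=1$ and to let $\eta$ tend to zero. q.e.d.

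**3.4. Proposition 6.** *If $\lambda>1$, then $a_1(n)\le C\,d_1(n)$ for all $n\ge0$.*

*Proof.* By (13) we have $r<D$. Put $\mu=\alpha_{r+1}/\alpha_r$, so that $0<\mu<\lambda$. By log-concavity,
$$\alpha_j=\lambda^j\quad(j\le r),\qquad\alpha_j\le\lambda^r\mu^{j-r}\quad(j\ge r).\tag{16}$$
For $m\ge1$, let
$$\nu=(\lambda\mu)^m,\qquad G=H_{2m}+\nu H_0,\qquad\kappa_m=2^d\,\frac{H_m\cdot G^d}{G^D}.$$
Apply (6) with $A=H_{n+m}$, $J=H_0^d$, and $(f^*)^nG$ in place of $H$. We get, for all $n\ge0$,
$$a_1(n+m)\le\kappa_m\bigl(a_1(n+2m)+\nu\,a_1(n)\bigr).\tag{17}$$

Let us estimate $\kappa_m$. Clearly $G^D\ge\nu^{D-r}a_r(2m)$. From (5), with $I=H_{2m}^j$, $J=H_0^{d-j}$ and $H_m$ in place of $H$, we also have
$$H_{2m}^j\cdot H_m\cdot H_0^{d-j}\le C\,a_j(m)\,a_{j+1}(m).$$
Expanding $G^d$, we find
$$\limsup_{m\to\infty}\kappa_m^{1/m}\le\max_{0\le j\le d}\ (\lambda\mu)^{r-1-j}\,\alpha_j\,\alpha_{j+1}\,\lambda^{-2r}.$$
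By (16), the term of index $j$ is equal to $(\mu/\lambda)^{r-1-j}/\lambda$ when $j<r$. It is at most $(\mu/\lambda)^{j-r}/\lambda$ when $j\ge r$. Hence
$$\limsup_{m\to\infty}\kappa_m^{1/m}\le1/\lambda .$$

Choose $\theta$ with $\max(1,\mu)<\theta<\lambda$. Both $\theta$ and $\lambda\mu/\theta$ are less than $\lambda$. So we can fix $m$ such that $\beta=\theta^m$ satisfies
$$\beta\ge4,\qquad\kappa_m^{-1}\ge\beta+\nu/\beta .$$
Then (17) implies
$$a_1(n+2m)-\beta\,a_1(n+m)\ge\frac\nu\beta\,\bigl(a_1(n+m)-\beta\,a_1(n)\bigr).$$
Thus, if the inequality
$$a_1(n+m)\ge\beta\,a_1(n)\tag{18}$$
holds for $n$, it holds for $n+m$. In each residue class modulo $m$ it holds for some $n$, because $a_1(n)^{1/n}$ tends to $\lambda>\theta$. So (18) is true for all large $n$.

For these $n$ we deduce from (18), (11) and (9) that
$$a_1(n)^{1/2}\le a_1(n+m)^{1/2}-a_1(n)^{1/2}\le C\sum_{j=0}^{m-1}d_1(n+j)^{1/2}\le C\,d_1(n)^{1/2}.$$
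The finitely many other values of $n$ only affect the constant. q.e.d.

## 4. Heights of orbits

**4.1.** Let $X$ and $f$ be as above. Let $h\ge1$ be a height function on $X(\bar K)$ attached to an ample line bundle, and let $\deg(f^n)$ be the first degree of $f^n$ with respect to any ample line bundle. The constants may now depend on these choices too.

**Theorem 1.** *There exists a constant $C$ with the following properties, for every $n\ge1$ and every point $P\in X(\bar K)$ at which $f^n$ is defined.*

i) *One has*
$$h(f^n(P))\le C\,\deg(f^n)\,h(P)+C\Bigl(\sum_{j=0}^{n-1}\deg(f^j)^{1/2}\Bigr)^2 .$$

ii) *If $\lambda>1$, then*
$$h(f^n(P))\le C\,\deg(f^n)\,h(P).$$

Recall that $s\le d$ is the largest integer such that $\lambda_s=\lambda^s$.

**Theorem 2.** *There exists a constant $C$ with the following properties, for the same $n$ and $P$.*

i) *If $\lambda=1$, then*
$$h(f^n(P))\le C\,n^{2d}\,h(P).$$

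ii) *If $\lambda>1$, then*
$$h(f^n(P))\le C\,n^{2s-2}\,\lambda^n\,h(P).$$

**4.2.** To prove these theorems, note that the ratio of $h$ to $1+h_W\circ\pi$ is bounded above and below. The same is true of the ratio of $\deg(f^n)$ to $d_1(n)$. Proposition 2, applied to $g=\pi\circ f^n$, therefore gives
$$h(f^n(P))\le C\,d_1(n)\,h(P)+C\,a_1(n).\tag{19}$$
Combining (19) with (12), we get Theorem 1 i). Combining it with Proposition 6, we get Theorem 1 ii).

Since $d_1(n)\le a_1(n)$, it also follows from (19) and Proposition 5 that
$$h(f^n(P))\le C\,n^{2r-2}\lambda^n\,h(P).$$
We always have $r\le d+1$, and $r\le s$ when $\lambda>1$ by (13). This proves Theorem 2.

**4.3. Corollary.** *Assume that $\lambda>1$, and let $P\in X(\bar K)$ be a point with a well defined forward orbit.*

i) *If $\deg(f^n)=O(n^\ell\lambda^n)$, the canonical height (2) is finite, and $\hat h(P)\le C\,h(P)$.*

ii) *If $\lambda_2<\lambda^2$, the sequence $\lambda^{-n}h(f^n(P))$ is bounded. Either it tends to zero, or it is bounded away from zero.*

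*Proof.* Assertion i) follows from Theorem 1 ii). In case ii) we have $s=1$. Applying Theorem 2 ii) to the point $f^n(P)$, we obtain
$$\lambda^{-n-m}\,h(f^{n+m}(P))\le C\,\lambda^{-n}\,h(f^n(P))$$
for all $n\ge0$ and $m\ge1$. So the upper limit of the sequence is finite, and it is at most $C$ times the lower limit. q.e.d.

In [Si], $\ell$ is defined as the infimum of the exponents for which $\deg(f^n)=O(n^\ell\lambda^n)$. If this infimum is not attained, i) applies only to the larger exponents. Theorem 1 ii) shows that normalizing by $\deg(f^n)$ itself gives a finite upper limit whenever $\lambda>1$.

**4.4.** Finally, we check that the exponents in Theorem 2 cannot be lowered. Let $E$ be an elliptic curve over $K$ with a point $Q$ of infinite order, and let $X=E^d$. The Néron-Tate height of $mQ$ is a positive constant times $m^2$.

Consider first the map
$$f(z_1,\dots,z_d)=(z_1+Q,\ z_2+z_1,\ \dots,\ z_d+z_{d-1}).$$
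Then $\lambda=1$, and $\deg(f^n)$ has order $n^{2d-2}$. The $i$-th coordinate of $f^n(0)$ is $\binom niQ$, so $h(f^n(0))$ has order $n^{2d}$. Thus Theorem 2 i) is sharp, and so is Theorem 1 i).

Next, for $1\le s\le d$, consider
$$f(z_1,\dots,z_d)=(2z_1,\ 2z_2+z_1,\ \dots,\ 2z_s+z_{s-1},\ z_{s+1},\ \dots,\ z_d).$$
Its dynamical degrees are $\lambda_k=4^{\min(k,s)}$ for $0\le k\le d$. For $P=(Q,0,\dots,0)$, the $s$-th coordinate of $f^n(P)$ is $\binom n{s-1}2^{n-s+1}Q$. So $h(f^n(P))$ has order $n^{2s-2}\,4^n$, and Theorem 2 ii) is sharp for every $s$.
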